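\documentclass[12pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Hel}{\mathcal{H}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\EndRemark}{\hfill$\triangle$}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aff}{Aff}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
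\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{On homotopy classes of stable Hamiltonian structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that stable Hamiltonian structures violate the h-principle in every odd dimension at least five: there are closed manifolds with two stable Hamiltonian structures that are homotopic as Hamiltonian structures, but not stably homotopic.
To prove this, we exhibit locally homogeneous stable Hamiltonian structures whose characteristic foliation is preserved, up to isotopy, by every stable homotopy.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $M$ be a closed oriented manifold of dimension $2n+1$.
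A \emph{Hamiltonian structure} on $M$ is a closed $2$-form $\omega$ such that $\omega^n$ vanishes nowhere.
It is \emph{stable} if there is a $1$-form $\lambda$ with
\begin{equation}
\label{eq:stable}
\lambda\wedge\omega^n>0,\qquad \ker\omega\subset\ker d\lambda .
\end{equation}
This condition goes back to Hofer and Zehnder \cite{HZ}, and it is the setting of the compactness theorem of symplectic field theory \cite{BEHWZ}.
A \emph{stable homotopy} is a smooth path of pairs $(\omega_t,\lambda_t)$ satisfying \eqref{eq:stable} along which the class $[\omega_t]$ is constant.

Hamiltonian structures in a given cohomology class are classified up to homotopy by their underlying almost contact structures, by a theorem of McDuff \cite{McDuff}.
Whether the same h-principle governs stable homotopy is a basic question of the theory initiated by Cieliebak and Volkov \cite{CV}.
Cieliebak, Frauenfelder and Paternain \cite{CFP-Mane} found stable hypersurfaces that are smoothly isotopic, but not through \emph{tame} stable hypersurfaces of the ambient symplectic manifold.
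For abstract stable homotopies, we are not aware of an earlier obstruction beyond the topological ones, in any dimension.

Our purpose is to answer the question negatively in all dimensions $2n+1\geq5$.
The obstruction comes from hyperbolic dynamics and the rigidity of lattices.
The method gives no information in dimension three.

\subsection{Main result}
\label{subsection:main}

For each $n\geq2$ we consider the following manifolds $M$ of dimension $2n+1$.
They are described as homogeneous spaces in Section \ref{section:models}.
\begin{itemize}
\item If $n=2m-1$, then $M$ is the unit tangent bundle of a closed complex hyperbolic manifold $N$ of complex dimension $m$.
\item If $n=2m-2$, let $N$ be a closed oriented real hyperbolic manifold of dimension $m+1$.
Then $M$ is the space of pairs formed by a unit tangent vector of $N$ and an oriented $2$-plane orthogonal to it.
For $m=2$ we give the plane its induced orientation, so that $M$ is the unit tangent bundle of $N$.
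\end{itemize}
Parallel transport along geodesics defines a flow on $M$.
It preserves the Liouville form $\lambda_0$.
It also preserves a closed, non-exact $2$-form $\omega_0$, which is a multiple of the curvature of the pulled back canonical bundle in the first case, and of the tautological plane bundle in the second.
For $s\neq0$, the form
\[
\omega_s=\omega_0+s\,d\lambda_0
\]
is a stable Hamiltonian structure whose kernel is tangent to the flow.

\begin{theorem}
\label{thm:main}
Let $n\geq2$ and let $M$ be as above.
Every Hamiltonian structure that is stably homotopic to $\omega_1$ has the form $\psi^*\omega_s$, where $s\in\R$ and $\psi$ is a diffeomorphism isotopic to the identity.
\end{theorem}

\begin{remark}
The closest earlier work is \cite{CFP-open}.
There, Cieliebak, Frauenfelder and Paternain use the five-dimensional example above, and the constraints that a second invariant $2$-form imposes on an Anosov flow, to show that stability is not an open condition.
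Related non-density results are due to Cardona and Gironella \cite{CG}.
Those results concern small perturbations, whereas Theorem \ref{thm:main} controls homotopies of arbitrary length.\EndRemark
\end{remark}

\subsection{Applications to the h-principle}
\label{subsection:applications}

Flexible methods produce a second stable Hamiltonian structure with the same topological invariants as $\omega_1$ and different dynamics.
This gives the following result.

\begin{theorem}
\label{thm:failure}
Let $n\geq2$ and let $M$ be as above.
There is a stable Hamiltonian structure $\omega'$ on $M$ that is homotopic to $\omega_1$ through cohomologous Hamiltonian structures, but is not stably homotopic to $\omega_1$.
\end{theorem}

In infinitely many dimensions, it does not help to let the cohomology class vary.

\begin{theorem}
\label{thm:varying}
Suppose that $n\geq4$ is even and $n\neq6$.
Then no smooth path of pairs satisfying \eqref{eq:stable} joins $\omega_1$ to $\omega'$.
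\end{theorem}

\subsection{Outline of the proof and organization of the paper}

Call a Hamiltonian structure on $M$ \emph{standard} if its characteristic foliation is isotopic to that of $\omega_1$.
We prove that, along a stable homotopy, being standard is both an open and a closed condition.

Section \ref{section:prelim} recalls the tools, and Section \ref{section:models} describes the models.
Their normal bundle carries an invariant pseudo-Riemannian metric and an invariant splitting into root spaces.
In Section \ref{section:split} we show that these data can be neither deformed nor degenerated.
The use of an invariant connection and of the vanishing of invariant tensors follows Kanai \cite{Kanai} and Benoist, Foulon and Labourie \cite{BFL}.
In Section \ref{section:recover} we recover the metric and the splitting from the two forms $\omega$ and $d\lambda$.
For $n\geq3$ this is done by a local formula.
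For $n=2$ we use transversely holomorphic geometry, in the spirit of Ghys \cite{Ghys}, together with the semicontinuity of Lyapunov exponents.
Theorem \ref{thm:main} is proved in Section \ref{section:proof}, and Theorems \ref{thm:failure} and \ref{thm:varying} in Section \ref{section:applications}.

\section{Preliminaries}
\label{section:prelim}

Unless stated otherwise, all objects are smooth and convergence means $C^\infty$ convergence.

\subsection{Transverse geometry}

Let $\F$ be an orientable one-dimensional foliation of a closed manifold $M$, with normal bundle $\nu=TM/T\F$.
A tensor or a connection on $\nu$ is \emph{basic} if it is locally pulled back from the local leaf space.
Thus a tensor is basic if and only if it is invariant under a flow that generates $\F$.
Its \emph{order} is its total number of indices.
Any natural construction of differential geometry can be applied on the local leaf spaces, and turns basic objects into basic objects.
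Lie brackets of sections of $\nu$ are always taken in this sense.

If $\F_j\to\F$, we identify all the normal bundles with a fixed hyperplane field transverse to $\F$, so that convergence of basic objects makes sense.
A basic object is recovered from its restrictions to finitely many transverse discs by flowing for a bounded time.
Convergence can therefore be checked on transverse discs.

A pair $(\omega,\lambda)$ satisfying \eqref{eq:stable} is called a \emph{stable pair}.
Both $\omega$ and $d\lambda$ are then basic for the characteristic foliation $\ker\omega$, and $\omega$ is nondegenerate on $\nu$.
Hence the equation
\begin{equation}
\label{eq:A}
d\lambda=\omega(A\,\cdot,\cdot)
\end{equation}
defines a basic endomorphism $A$ of $\nu$.

\subsection{Helicity}

Let $\eta$ be a closed $2$-form on a closed oriented manifold $M^{2n+1}$ such that $\eta^n$ is exact.
For $\omega=\eta+d\beta$, set
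\begin{equation}
\label{eq:helicity}
\Hel_\eta(\omega)=\int_0^1\!\int_M\beta\wedge(\eta+t\,d\beta)^n\,dt .
\end{equation}

\begin{lemma}
\label{lemma:helicity}
The number $\Hel_\eta(\omega)$ is independent of $\beta$, continuous in $\omega$, and invariant under isotopies of $\omega$.
\end{lemma}
\begin{proof}
The forms $(\eta+t\,d\beta)^n$ are exact, which gives the first claim.
By Hodge theory, $\beta$ can be chosen to depend continuously on $\omega$.
An integration by parts shows that the derivative of $\Hel_\eta$ at $\omega$ in the direction $d\gamma$ is $\int_M\gamma\wedge\omega^n$.
Along an isotopy we have $\gamma=\iota_V\omega$ for a vector field $V$, and $\iota_V\omega\wedge\omega^n=0$ because $\omega^{n+1}=0$.
\end{proof}

\subsection{Two h-principles}

On an oriented manifold of odd dimension, homotopy classes of $2$-forms of maximal rank correspond to homotopy classes of almost contact structures, that is, of complex structures on $\R\oplus TM$ inducing the orientation.

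\begin{theorem}[\cite{McDuff}, see also \cite{EM}]
\label{thm:McDuff}
Two cohomologous Hamiltonian structures that are homotopic through $2$-forms of maximal rank are homotopic through cohomologous Hamiltonian structures.
\end{theorem}

\begin{theorem}[\cite{BEM}]
\label{thm:BEM}
An almost contact structure that is a contact structure near a closed subset is homotopic, relative to that subset, to a contact structure.
\end{theorem}

\subsection{Connections with parallel torsion and curvature}
\label{subsection:connections}

The following facts are proved in \cite{Nomizu} and \cite[Chapters VI and X]{KN}.
Let $\nabla$ be an affine connection whose torsion $T$ and curvature $R$ are parallel.
Let $V$ be a tangent space, and let $\fs\subset\End V$ be the Lie algebra of endomorphisms that annihilate $T$ and $R$.
Then $\fs$ contains all the $R(u,v)$, and $\fs\oplus V$ is a Lie algebra for the bracket that extends the one of $\fs$ by
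\begin{equation}
\label{eq:Nomizu}
[a,u]=au,\qquad [u,v]=-R(u,v)-T(u,v)\qquad(a\in\fs,\ u,v\in V).
\end{equation}
Given two such connections, a linear isomorphism of tangent spaces that matches torsion and curvature is the derivative of a unique germ of affine isomorphism.
If both manifolds are complete and simply connected, this germ extends to a global affine isomorphism.

Let $G/H$ be a homogeneous space with an $H$-invariant splitting $\fg=\fh\oplus\fm$.
Its \emph{canonical connection} $\nabla_0$ is complete, and all $G$-invariant tensors are parallel for it.
Its torsion and curvature at the base point are
\[
T_0(u,v)=-[u,v]_\fm,\qquad R_0(u,v)=-\ad\,[u,v]_\fh .
\]

\subsection{Rigidity and regularity theorems}

We use the following classical results.

\begin{theorem}
\label{thm:classical}
\hfill
\begin{enumerate}[label=(\roman*),font=\normalfont]
\item \textup{\cite{Weil}} Let $\Gamma$ be a cocompact lattice in a connected noncompact simple Lie group $G$ with trivial center and $\dim G>3$.
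The conjugacy class of the inclusion is open in $\Hom(\Gamma,G)$.
\item \textup{\cite{NR}} Among the Lie brackets on a real vector space, the isomorphism class of a semisimple bracket is open.
\item \textup{\cite{RS}} Let a real reductive algebraic group act algebraically and linearly on a Euclidean space, with image stable under transposition.
If a vector has minimal length in its orbit, then this orbit is closed.
\item \textup{\cite{HPS,Hasselblatt}} Suppose that the exponential rates of contraction and of expansion of a smooth Anosov flow all lie in an interval $[r_1,r_2]$ with $0<r_1\leq r_2<2r_1$.
Then its weak stable and weak unstable bundles are of class $C^1$.
\end{enumerate}
\end{theorem}

Recall also that the orbit map of a Lie group action onto a locally closed orbit is open.
Thus, if $x_j\to x$ within such an orbit, then $x_j=g_jx$ with $g_j\to1$.

\section{The homogeneous models}
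\label{section:models}

\subsection{Definition of the models}

Fix $n\geq2$.
In the \emph{real case} $n=2m-2$, let
\[
G=SO_0(m+1,1),\qquad K=SO(m+1),\qquad C=SO(2)\times SO(m-2)\subset SO(m),
\]
where $SO(m)$ is the stabilizer of a unit tangent vector of $G/K$.
In the \emph{complex case} $n=2m-1$, let $G=PU(m,1)$ and $K=U(m)$, and let $C=U(m-1)$ be the stabilizer of a unit tangent vector.
In both cases $\fg$ is simple and $G$ has trivial center.

Let $X\in\fg$ generate the translations along the geodesic of the chosen vector.
Let $Z\in\fc$ generate the first factor of $C$ in the real case, and the center of $C$ in the complex case.
The centralizer of $\ft=\R X\oplus\R Z$ is $\fh=\fc\oplus\R X$, the Lie algebra of the connected group $H=C\exp(\R X)$.
Let $\fm$ be the orthogonal complement of $\fh$ for the Killing form.
Under $\ft$ it decomposes as
\[
\fm\otimes\C=\bigoplus_{\alpha\in\Delta}\fm_\alpha .
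\]
After rescaling $X$ and $Z$, the pairs $(\alpha(X),\alpha(Z))$ and the dimensions of the $\fm_\alpha$ are as follows, where a zero means that the root is absent.
\begin{equation}
\label{eq:roots}
\begin{array}{l|cccc}
&\pm(1,i),\ \pm(1,-i)&\pm(1,0)&\pm(0,i)&\pm(2,0)\\ \hline
\text{real case}&1&m-2&m-2&0\\
\text{complex case}&m-1&0&0&1
\end{array}
\end{equation}
We call the integer $\alpha(X)$ the \emph{weight} of $\alpha$.
Write $\fm=\fm^0\oplus\fm'$ for the splitting into the parts of zero and nonzero weight.
Let $B$ be the multiple of the Killing form with $B(X,X)=1$.

Let $\Gamma\subset G$ be a torsion-free cocompact lattice, and set
\[
N=\Gamma\backslash G/K,\qquad M=\Gamma\backslash G/C,\qquad Y=G/H .
\]
This is the manifold $M$ of Section \ref{subsection:main}.
The space $K/C$ is simply connected, hence so are $G/C$ and $Y$, and $\pi_1M=\Gamma$.
Right multiplication by $\exp(tX)$ is a flow on $M$.
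We denote its orbit foliation by $\F_0$.
The local leaf spaces of $\F_0$ are open subsets of $Y$, so $G$-invariant objects on $Y$ give basic objects on $M$.
In particular we obtain a basic connection $\nabla_0$ and a basic splitting $\nu\otimes\C=\bigoplus\nu_\alpha$.
For the metric given by a $C$-invariant inner product on $\fm$, the flow multiplies lengths in $\nu_\alpha$ by $e^{-t\alpha(X)}$.

\subsection{Algebraic properties}

Define a symmetric form on $\fm$ by
\[
g_0(u,v)=\tr\big(T_0(u,\cdot)\circ T_0(v,\cdot)\big),
\]
and let $\ell_0:\Lambda^2\fm'\to\fm^0$ be the $\fm^0$-component of the bracket.

\begin{lemma}
\label{lemma:algebra}
\hfill
\begin{enumerate}[label=(\roman*),font=\normalfont]
\item The algebra $\fh$ acts faithfully on $\fm$.
It is spanned by the $R_0(u,v)$, and it is the full annihilator of $(T_0,R_0)$ in $\End\fm$.
\item The orbit of $(T_0,R_0)$ under $O(\fm,B)$ is closed.
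\item If $n\geq3$, then $g_0=B(U\cdot,\cdot)$, where $U$ commutes with $\ft$ and has positive real eigenvalues.
\item If $n\geq3$ and $\ell_0^*$ denotes the adjoint with respect to $g_0$, then $\ell_0\ell_0^*$ is invertible.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The kernel of the action of $\fh$ on $\fm$ and the subspace $\fm+[\fm,\fm]$ are ideals of $\fg$.
This gives the first two claims.
By \eqref{eq:Nomizu}, an element of the annihilator defines a derivation of $\fg$ that preserves $\fh$.
This derivation is inner, and $\fh$ is its own normalizer.

(ii) The Cartan involution $\vartheta$ associated with $K$ preserves $\fh$ and $\fm$, so it fixes $\tau=(T_0,R_0)$.
Equip $\fm$ and its tensor powers with the inner product $-B(\vartheta\cdot,\cdot)$.
Every element of $O(\fm,B)$ has the form $ke^y$, where $k$ is orthogonal and $y$ is symmetric and anticommutes with $\vartheta$.
The function $t\mapsto|e^{ty}\tau|^2$ is convex.
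It is even because $\vartheta e^{ty}\tau=e^{-ty}\tau$.
Hence $\tau$ has minimal length in its orbit, and Theorem \ref{thm:classical}(iii) applies.

(iii) Let $\fu=\fh_\fu\oplus\fm_\fu$ be the compact real form determined by $\vartheta$.
It is $\mathfrak{so}(m+2)$ with $m\geq3$, or $\mathfrak{su}(m+1)$, so it is simple.
For $u\in\fm_\fu$, the map $T_0(u,\cdot)$ is skew-symmetric for the negative definite form $B$.
Hence $g_0\leq0$ on $\fm_\fu$, and its kernel consists of those $u$ with $[u,\fm_\fu]\subset\fh_\fu$.
This kernel is $\fh_\fu$-invariant, so it is the sum of its intersections with the spaces $\fm_\alpha\oplus\fm_{-\alpha}$.
Let $\fn$ be one of these intersections and let $\fn^\perp$ be its orthogonal complement in $\fm_\fu$.
We have $[\fn,\fn^\perp]\subset\fh_\fu$ and
\[
B([\fn,\fn^\perp],\fh_\fu)=B(\fn^\perp,[\fh_\fu,\fn])=0,
\]
so $[\fn,\fn^\perp]=0$.
It follows that $\fn+[\fn,\fn]$ is an ideal of $\fu$.
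It is proper, because it lies in $\fn\oplus\fh_\fu$.
Hence $\fn=0$.
Thus $g_0$ and $B$ are both negative definite and $\fh_\fu$-invariant on $\fm_\fu$, which proves the claim.

(iv) The space $\fm'$ is the sum of the nonzero eigenspaces of $\ad X$ in $\fg$, so $\fm'+[\fm',\fm']$ is an ideal.
Hence $\ell_0$ is surjective.
The complexifications of $\fm^0$ and $\fm'$ are defined over $\fm_\fu$, where $g_0$ is definite, and the claim follows.
\end{proof}

\subsection{Invariant forms}

Let $\fz(\fh)=\fz(\fc)\oplus\R X$ be the center of $\fh$.
For $\xi\in\fz(\fh)$, the differential of the left-invariant form $B(\xi,\cdot)$ on $G$ descends to a closed $G$-invariant form $\omega^\xi$ on $Y$, given on $\fm$ by
\begin{equation}
\label{eq:KKS}
\omega^\xi(u,v)=-B([\xi,u],v).
\end{equation}
The form $B(X,\cdot)$ itself descends to a $1$-form $\lambda_0$ on $M$, with $d\lambda_0=\omega^X$.
We set
\[
\omega_s=\omega^{Z+sX}=\omega_0+s\,d\lambda_0 .
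\]
Orient $M$ by $\lambda_0\wedge\omega_1^n$, and let $P(s)=\int_M\lambda_0\wedge\omega_s^n$.
By \eqref{eq:roots} and \eqref{eq:KKS}, there is a constant $c>0$ such that
\begin{equation}
\label{eq:P}
P(s)=c\,s^{m-2}(1+s^2)\quad\text{(real case)},\qquad P(s)=c\,s\,(1+s^2)^{m-1}\quad\text{(complex case)}.
\end{equation}
The form $\omega_s$ is a Hamiltonian structure exactly when $P(s)\neq0$, and it is then stabilized by $\pm\lambda_0$.

\begin{lemma}
\label{lemma:forms}
\hfill
\begin{enumerate}[label=(\roman*),font=\normalfont]
\item Every closed parallel $2$-form on $Y$ equals $\omega^\xi$ for some $\xi\in\fz(\fh)$.
\item The form $\omega^\xi$ is exact on $M$ if and only if $\xi\in\R X$.
The class $[\omega_0]$ is a nonzero real multiple of the first Chern class of a complex line bundle.
\item The form $\omega_s^n$ is exact for every $s$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) A parallel form is annihilated by the curvature, hence by $\fh$, so it is $G$-invariant.
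By Whitehead's lemma, its pullback to $G$ is the differential of $B(\xi,\cdot)$ for some $\xi\in\fg$.
Since $\fh$ lies in the kernel of this pullback, $\xi$ centralizes $\fh$.

(ii) For $\xi\in\fz(\fc)$, the form $\omega^\xi$ is the Chern--Weil form of the principal $C$-bundle $\Gamma\backslash G\to M$ associated with $B(\xi,\cdot)|_\fc$.
For $\xi=Z$ this linear form is proportional to the differential of a character of $C$.
It remains to see that $[\omega^\xi]\neq0$ for $0\neq\xi\in\fz(\fc)$.
In the real case $K$ is semisimple, so the class is already nonzero on the fiber $K/C$ of $M\to N$.
In the complex case it is a nonzero multiple of the pullback of $c_1(N)$.
This pullback is nonzero by the Gysin sequence, since the fiber is a sphere of dimension at least $3$.

(iii) We have $\omega_s^n=P(s)\mu$ for a fixed invariant form $\mu$.
Differentiating gives $P'(s)\mu=n\,d\lambda_0\wedge\omega_s^{n-1}$, so $\mu$ is exact.
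\end{proof}

\section{Rigidity of split structures}
\label{section:split}

\begin{definition}
A \emph{split structure} $\cS=(\F,g,(\nu_\alpha)_{\alpha\in\Delta})$ on $M$ consists of an orientable one-dimensional foliation $\F$, a basic nondegenerate symmetric form $g$ on its normal bundle, and a basic splitting $\nu\otimes\C=\bigoplus\nu_\alpha$ with $\overline{\nu_\alpha}=\nu_{\bar\alpha}$.
It is \emph{homogeneous} if the foliation and the splitting are those of Section \ref{section:models}, and $g$ comes from a $G$-invariant form on $Y$ that equals $g_0$ when $n\geq3$.
\end{definition}

Let $\pi_\alpha$ be the projections of the splitting, and let $\nabla^g$ be the basic Levi-Civita connection of $g$.
The \emph{connection of $\cS$} is the real basic connection
\[
\nabla=\sum_\alpha\pi_\alpha\circ\nabla^g\circ\pi_\alpha .
\]
It preserves the splitting.
If $\cS$ is homogeneous, then $\nabla=\nabla_0$.
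Indeed, the difference is given by a $\ft$-equivariant map $\fm\to\bigoplus\End\fm_\alpha$, and $\ft$ acts trivially on the target.

\subsection{Basic tensors are parallel}

A splitting indexed by $\Delta$ grades all tensor bundles, by giving the weight $\alpha(X)$ to $\nu_\alpha$ and the opposite weight to its dual.

\begin{lemma}
\label{lemma:weights}
Let $\F_j\to\F_0$.
Suppose that the complexified normal bundles have continuous basic splittings $(\nu_{j,\alpha})$ converging uniformly to the homogeneous one.
Then, for large $j$, every continuous basic tensor of order at most $5$ for $\F_j$ has weight zero.
\end{lemma}
\begin{proof}
Let $V_j$ be the vector field tangent to $\F_j$ with $\lambda_0(V_j)=1$, and identify the normal bundles with $\ker\lambda_0$.
The logarithmic derivative of the length along the linearized flow of $V_j$ is a continuous function on the unit sphere bundle.
These functions converge uniformly, and the limit equals $-\alpha(X)$ on $\nu_\alpha$.
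So, for large $j$, the function differs from $-\alpha(X)$ by at most $1/10$ on the invariant bundle $\nu_{j,\alpha}$.
A nonzero tensor of order at most $5$ and of nonzero weight therefore grows exponentially in one time direction.
The graded components of a continuous basic tensor are invariant and bounded, so those of nonzero weight vanish.
\end{proof}

\begin{lemma}
\label{lemma:parallel}
Let $\cS_j$ be split structures converging to a homogeneous one.
For large $j$, there are basic connections $\nabla_j'\to\nabla_0$ such that every basic tensor of order at most $4$ for $\F_j$ is $\nabla_j'$-parallel.
In particular, $\nabla_j'$ has parallel torsion and curvature.
\end{lemma}
\begin{proof}
We omit the index $j$.
Let $\nabla$ be the connection of $\cS$ and $R$ its curvature.
Write $\nu=\nu^0\oplus\nu'$ for the parts of zero and nonzero weight, and $\pi^0$ for the projection to $\nu^0$.

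Let $S$ be a basic tensor of order at most $4$.
By Lemma \ref{lemma:weights}, both $S$ and $\nabla S$ have weight zero.
For $u\in\nu_\alpha$, the tensor $\nabla_uS$ has weight $\alpha(X)$, as a contraction of $\nabla S$ with $u$.
It also has weight zero, because $\nabla$ preserves the grading.
Hence
\[
\nabla_uS=0\qquad\text{for all }u\in\nu'.
\]
If $\fm^0=0$, we can take $\nabla'=\nabla$.

Otherwise $n\geq4$.
For sections $u,v$ of $\nu'$, the formula $\ell(u\wedge v)=\pi^0[u,v]$ defines a basic tensor, and
\[
R(u,v)\cdot S=-\nabla_{[u,v]}S=-\nabla_{\ell(u\wedge v)}S .
\]
In the homogeneous limit, $\ell=-\pi^0T_0=\ell_0$.
By Lemma \ref{lemma:algebra}(iv), for large $j$ the map $\ell$ has the basic right inverse $\sigma=\ell^*(\ell\ell^*)^{-1}$, where the adjoint is taken for the restrictions of $g$.
Define
\[
\nabla'_w=\nabla_w+R(\sigma\pi^0w).
\]
This connection is basic, does not depend on $S$, and satisfies $\nabla'S=0$.
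In the homogeneous limit, $R_0\circ\sigma$ is a $\ft$-equivariant map from $\fm^0$ to $\fh$, so it vanishes.
Therefore $\nabla_j'\to\nabla_0$.
\end{proof}

\begin{corollary}
\label{cor:basic}
\hfill
\begin{enumerate}[label=(\roman*),font=\normalfont]
\item Every basic function for $\F_0$ is constant.
Every closed basic $2$-form for $\F_0$ equals $\omega^\xi$ for some $\xi\in\fz(\fh)$.
\item A standard Hamiltonian structure in the class $[\omega_0]$ is isotopic to some $\omega_s$.
\item If $(\omega_s,\lambda)$ is a stable pair, then $d\lambda=a\,d\lambda_0$ for a constant $a\neq0$, and
\begin{equation}
\label{eq:volume}
\int_M\lambda\wedge\omega_s^n=aP(s).
\end{equation}
\end{enumerate}
\end{corollary}
\begin{proof}
For (i), apply Lemma \ref{lemma:parallel} to a constant sequence and use Lemma \ref{lemma:forms}(i).
Statement (ii) and the equality $d\lambda=a\,d\lambda_0$ then follow from Lemma \ref{lemma:forms}(ii).
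Since $\lambda-a\lambda_0$ is closed and $\omega_s^n$ is exact, we obtain \eqref{eq:volume}, which implies $a\neq0$.
\end{proof}

\subsection{The rigidity statement}

\begin{proposition}
\label{prop:rigidity}
Let $\cS_j\to\cS$ be a convergent sequence of split structures, with foliations $\F_j\to\F$.
Suppose that either
\begin{enumerate}[label=(\alph*),font=\normalfont]
\item $\cS$ is homogeneous, or
\item every $\cS_j$ is isotopic to a homogeneous split structure.
\end{enumerate}
Then $\F_j$ is isotopic to $\F$ for large $j$.
\end{proposition}
\begin{proof}
Let $\nabla$ be the connection of $\cS$.
In case (a), let $\nabla_j$ be the connection given by Lemma \ref{lemma:parallel}.
In case (b), let $\nabla_j$ be the connection of $\cS_j$.
In both cases $\nabla_j\to\nabla$, and all these connections have parallel torsion and curvature.
Fix $x\in M$, and denote the values of these tensors at $x$ by $(T_j,R_j)\to(T,R)$.

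\medskip
\noindent\emph{Step 1. There are linear isomorphisms $u_j:\fm\to\nu_{j,x}$, converging to an isomorphism $u$, that carry $(T_0,R_0)$ to $(T_j,R_j)$.}

Consider case (a), and identify all the spaces $\nu_{j,x}$ with $\fm$.
Let $\fh_j\subset\End\fm$ be the span of the values of $R_j$, and let $\fs_j\supset\fh_j$ be the annihilator of $(T_j,R_j)$.
By Lemma \ref{lemma:algebra}(i) and the semicontinuity of rank,
\[
\dim\fh\leq\dim\fh_j\leq\dim\fs_j\leq\dim\fh
\]
for large $j$.
Hence $\fh_j=\fs_j$ and $\fh_j\to\fh$.
The Lie algebras $\fg_j=\fh_j\oplus\fm$ defined by \eqref{eq:Nomizu} thus converge to $\fg$.
By Theorem \ref{thm:classical}(ii), there are isomorphisms of Lie algebras $\Phi_j:\fg_j\to\fg$ converging to the identity.

Let $\xi=Z+X$, so that $\ad\xi$ vanishes on $\fh$ and is invertible on $\fm$.
Choose $\xi_j\in\Phi_j(\fh_j)$ converging to $\xi$.
The adjoint action $G\times\fh\to\fg$ is a submersion at $(1,\xi)$.
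After composing $\Phi_j$ with inner automorphisms tending to the identity, we may therefore assume that $\xi_j\in\fh$.
Then $\ad\xi_j$ preserves $\fh$ and $\fm$, and has disjoint spectra on them.
Any subspace invariant under $\ad\xi_j$ is thus the sum of its intersections with $\fh$ and $\fm$.
The subspaces $\Phi_j(\fh_j)$ and $\Phi_j(\fm)$ are invariant and converge to $\fh$ and $\fm$, so they are equal to $\fh$ and $\fm$ for large $j$.
We take $u_j=(\Phi_j|_\fm)^{-1}$.

In case (b), there are isomorphisms $\fm\to\nu_{j,x}$ carrying $(T_0,R_0)$ to $(T_j,R_j)$, and we must make them converge.
Let $B_j$ be the image of $B$.
The form $B|_\fm$ is a fixed linear combination of contractions of $T_0\otimes T_0$ and $R_0$, as one sees by computing $\tr(\ad u\,\ad v)$ from \eqref{eq:Nomizu}.
Hence the forms $B_j$ converge.

We claim that their limit is nondegenerate.
Denote by $g_j\to g$ the metrics of the split structures.
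For $n\geq3$ the determinant of $B_j$ with respect to $g_j$ is a nonzero constant, and the claim follows.
For $n=2$ it is a nonzero function of $x$ that is constant on $M$, and we need a lower bound on it that is uniform in $j$.
We obtain this bound from a characteristic class.
Let $I_j$ be the endomorphism equal to $\alpha(X)=\pm1$ on $\nu_{j,\alpha}$, and let $Z_j$ be the one equal to $\alpha(Z)$.
By \eqref{eq:KKS}, the form $-B_j(Z_j\cdot,\cdot)$ is closed and represents $[\omega_0]\neq0$.
Hence the limit $B_\infty$ of the parallel forms $B_j$ is not zero, and it is parallel for $\nabla$.
Now $B_j$ pairs $\nu_{j,\alpha}$ only with $\nu_{j,-\alpha}$, so the same holds in the limit.
For $n=2$ these bundles are lines, and the two pairs $\{\pm\alpha\}$ are complex conjugate.
A nonzero real form of this type is nondegenerate, which proves the claim.

We can therefore choose isometries $v_j:(\fm,B)\to(\nu_{j,x},B_j)$ converging to an isomorphism.
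The tensors $v_j^*(T_j,R_j)$ form a convergent sequence in the $O(\fm,B)$-orbit of $(T_0,R_0)$.
By Lemma \ref{lemma:algebra}(ii), they equal $k_j(T_0,R_0)$ for a convergent sequence $k_j\in O(\fm,B)$.
We take $u_j=v_jk_j$.

\medskip
\noindent\emph{Step 2. The holonomy representations are conjugate.}

Let $\widehat G=\Aff(Y,\nabla_0)$.
By Section \ref{subsection:connections}, its isotropy group is the stabilizer of $(T_0,R_0)$ in $GL(\fm)$, a real algebraic group with Lie algebra $\fh$.
Hence $\widehat G$ has finitely many components, and its identity component is $G$.
By Step 1 and Section \ref{subsection:connections}, the local leaf spaces of $\F_j$ have affine charts in $Y$, and the changes of charts are restrictions of elements of $\widehat G$.
We obtain developing submersions and holonomy representations
\[
D_j:\widetilde M\to Y,\qquad\rho_j:\Gamma\to\widehat G .
\]
We normalize $D_j$ so that it sends a fixed lift of $x$ to the base point, with transverse derivative $u_j^{-1}$.
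The limit $(\F,\nabla,u)$ gives $(D,\rho)$ in the same way.
Along a path, $D_j$ is computed by solving ordinary differential equations whose coefficients converge, so $D_j\to D$ on compact sets.
An affine transformation is determined by its $1$-jet at one point, so $\rho_j\to\rho$.

Let $\mathcal O\subset\Hom(\Gamma,\widehat G)$ be the conjugacy class of the inclusion of $\Gamma$.
It is open by Theorem \ref{thm:classical}(i).
It is also closed.
Indeed, suppose that $h_j\gamma h_j^{-1}$ is bounded for each $\gamma\in\Gamma$, where $h_j\in G$.
Then the points $h_j^{-1}K$ of $G/K$ remain bounded, since otherwise $\Gamma$ would fix a point at infinity.
So $(h_j)$ has a convergent subsequence.
In case (a) we have $\rho\in\mathcal O$, and in case (b) we have $\rho_j\in\mathcal O$.
In either case, we conclude that $\rho_j=h_j\rho h_j^{-1}$ for large $j$, with $h_j\to1$.

\medskip
\noindent\emph{Step 3. Construction of the isotopy.}

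This is the usual Ehresmann--Thurston argument.
Replacing $D_j$ by $h_j^{-1}D_j$, we may assume that all the $D_j$ are $\rho$-equivariant.
Fix a Riemannian metric on $M$.
For $p\in\widetilde M$, let $\Sigma_p$ be the geodesic disc normal to $\F$ at $p$, of a small fixed radius.
Then $D$ maps $\Sigma_p$ diffeomorphically onto a neighborhood of $D(p)$.
By equivariance and the compactness of $M$, for large $j$ and every $p$ there is a unique point $\phi_j(p)\in\Sigma_p$ with
\[
D(\phi_j(p))=D_j(p).
\]
The maps $\phi_j$ descend to $M$ and converge to the identity.
For large $j$ they are diffeomorphisms isotopic to the identity, and they carry $\F_j$ to $\F$.
\end{proof}

\section{Split structures from stable pairs}
\label{section:recover}

In this section, $(\omega^j,\lambda^j)\to(\omega,\lambda)$ is a convergent sequence of stable pairs on $M$ whose limit is a stable pair.
We denote by $\F_j\to\F$ the characteristic foliations, and by $A_j\to A$ the endomorphisms defined by \eqref{eq:A}.

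\begin{proposition}
\label{prop:recover}
Suppose that either
\begin{enumerate}[label=(\alph*),font=\normalfont]
\item $\omega=\omega_s$ for some $s$, or
\item $\omega^j=\psi_j^*\omega_{s_j}$ for all $j$, where $\psi_j$ is isotopic to the identity.
\end{enumerate}
After passing to a subsequence, there are split structures $\cS_j\to\cS$ with foliations $\F_j\to\F$ that satisfy the corresponding hypothesis of Proposition \ref{prop:rigidity}.
\end{proposition}

\subsection{Bounds on the parameters}

Consider a stable pair $(\omega_s,\lambda)$, with $d\lambda=a\,d\lambda_0$.
By \eqref{eq:KKS}, the endomorphism $A$ acts on $\nu_\alpha$ by the scalar $a\,\alpha(X)/\alpha(Z+sX)$.
Its eigenvalues are therefore
\begin{equation}
\label{eq:eigenvalues}
\frac a{s+i},\qquad\frac a{s-i},\qquad\frac as\ \ (\text{if }n\geq3),\qquad0\ \ (\text{if $n\geq4$ is even}).
\end{equation}
They are distinct, and the eigenspaces are the bundles $\nu_\alpha\oplus\nu_{-\alpha}$.

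In case (a), we let $(s,a)$ be the parameters of the limit.
In case (b), Corollary \ref{cor:basic} gives $d\lambda^j=a_j\psi_j^*d\lambda_0$, and we define $(s,a)$ by the next lemma.

\begin{lemma}
\label{lemma:bounds}
In case \textup{(b)}, a subsequence of $(s_j,a_j)$ converges to a pair $(s,a)$ with $aP(s)>0$.
\end{lemma}
\begin{proof}
By Lemma \ref{lemma:helicity}, the numbers
\[
\Hel_{\omega_0}(\omega^j)=\Hel_{\omega_0}(\omega_{s_j})=\int_0^{s_j}P(t)\,dt
\]
converge, so $(s_j)$ is bounded.
The eigenvalues $a_j/(s_j+i)$ of $A_j$ are bounded, so $(a_j)$ is bounded.
Finally, \eqref{eq:volume} gives $a_jP(s_j)\to\int_M\lambda\wedge\omega^n>0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:recover} for $n\geq3$}

In both cases, the characteristic polynomial of $A_j$ converges uniformly on $M$ to that of the model with parameters $(s,a)$.
Surround the eigenvalues \eqref{eq:eigenvalues} by small disjoint discs, symmetrically with respect to complex conjugation.
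For large $j$, and for the limit, we obtain spectral projections $p_k$ of the complexified normal bundle.
They are smooth and basic, and they converge.

The formula
\[
\Theta(u,v)=-\sum_{k,l}\ \sum_{r\notin\{k,l\}}p_r[p_ku,p_lv]
\]
defines a real basic tensor.
On a model, $\Theta=T_0$.
Indeed, $\nabla_0$ preserves the images of the $p_k$, so
\[
p_rT_0(p_ku,p_lv)=-p_r[p_ku,p_lv]\qquad\text{for }r\notin\{k,l\}.
\]
The other components of $T_0$ vanish, because no element of $\Delta$ is twice another one.

Define a basic symmetric form $g$ and a basic endomorphism $Q$ by
\[
g(u,v)=\tr\big(\Theta(u,\cdot)\circ\Theta(v,\cdot)\big)=\omega(Qu,v),
\]
and define $g_j$ and $Q_j$ in the same way from $(\omega^j,\lambda^j)$.
Then $g_j\to g$ and $Q_j\to Q$.
On the model we have $g=g_0$ and, by \eqref{eq:KKS},
\[
Q=-\ad(Z+sX)^{-1}\circ U .
\]
By Lemma \ref{lemma:algebra}(iii), this endomorphism preserves each $\nu_\alpha$, and its spectra on $\nu_\alpha$ and on $\nu_{-\alpha}$ lie in opposite open rays.

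In both cases (a) and (b), the characteristic polynomials of $Q_j$, and of $p_kQ_jp_k$ acting on the image of $p_k$, converge uniformly to those of the model with parameters $(s,a)$.
Hence $g$ is nondegenerate, and so is $g_j$ for large $j$.
Moreover, the spectral projections of $p_kQ_jp_k$ for the two parts of the model spectrum split the image of $p_k$ into two smooth basic subbundles $\nu_{j,\pm\alpha}$.
These converge to the subbundles defined in the same way for the limit.
We have obtained split structures $\cS_j\to\cS$.
The construction is natural under diffeomorphisms and gives the homogeneous split structure on a model, so the required hypothesis holds.
\qed

\subsection{Proof of Proposition \ref{prop:recover} for $n=2$}

Here $T_0=0$, and the splitting has to be found by a global argument.
All weights are $\pm1$, so the flow of the model is Anosov.

\subsubsection{A transverse complex structure}

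We first note that the eigenvalues of $A_j$ are constant on $M$ for large $j$.
This is clear in case (b).
In case (a), let $V_j$ be the vector field tangent to $\F_j$ with $\lambda_0(V_j)=1$.
It is Anosov for large $j$, and it preserves the volume form $\lambda_0\wedge(\omega^j)^2$.
Hence it has a dense orbit, and the coefficients of the characteristic polynomial of $A_j$ are constant.

By \eqref{eq:eigenvalues}, $A_j$ has non-real eigenvalues $f_j\to a/(s+i)$ and $\bar f_j$.
Each eigenspace is the kernel of a complex $2$-form on a space of dimension $4$, so it has dimension $2$.
These eigenspaces define a basic almost complex structure $J_j$, and $J_j$ converges to the structure $J$ defined by $A$.
The form $d\lambda^j-\bar f_j\omega^j$ is closed, nowhere zero and of type $(2,0)$.
Hence $J_j$ and $J$ are integrable on the local leaf spaces.

We shall find basic holomorphic endomorphisms $I_j$ of the normal bundles, with $I_j^2=1$, whose eigenspaces are the contracting and the expanding line for $\F_j$.
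On the model, this endomorphism is $\ad X$.
The equation $\bar\partial I_j=0$ on a transverse disc is an overdetermined elliptic system whose coefficients converge.
Therefore any uniformly bounded sequence of basic solutions has a subsequence that converges smoothly on $M$.

\subsubsection{Case \textup{(a)}}

The stable and unstable subbundles of the normal bundle of $V_j$ converge uniformly to those of the model.
They are preserved by $J_j$, since $J_j$ is bounded and commutes with the flow.
Let $I_j$ be equal to $1$ on the first and to $-1$ on the second.
The rates of contraction and expansion tend to $1$, so $I_j$ is of class $C^1$ by Theorem \ref{thm:classical}(iv).

Apply Lemma \ref{lemma:weights} to the splitting into the common eigenspaces of $I_j$ and $A_j$.
The tensor $\bar\partial I_j$ is continuous, basic and of order $3$.
All its components have odd weight, so it vanishes.
Thus $I_j$ is holomorphic, hence smooth, and $I_j\to\ad X$ smoothly.
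The same argument shows that $\ad X$ is holomorphic on the model.

\subsubsection{Case \textup{(b)}}

Let $I_j=\psi_j^*(\ad X)$.
We must show that this sequence is uniformly bounded.
If not, a subsequence of $I_j/\sup|I_j|$ converges to a basic holomorphic endomorphism $I_\infty\neq0$ with $I_\infty^2=0$.
Since $M$ is connected, the zero set of $I_\infty$ has measure zero.

Let $\varphi_j^t$ be the flow of the vector field $V_j$ tangent to $\F_j$ with $\lambda(V_j)=1$.
It preserves the volume form $\mu_j=\lambda\wedge(\omega^j)^2$.
Fix a metric on $\ker\lambda$, with which we identify all the normal bundles, and put
\[
E_j(t)=\int_M\log\big\|d\varphi_j^t|_{\nu_j}\big\|\,\mu_j\qquad(t>0).
\]
Define $\varphi^t$, $\mu$ and $E(t)$ in the same way for the limit.
The function $E_j$ is subadditive, and changing the metric modifies it by an amount that is bounded in $t$.
For the pullback by $\psi_j$ of a homogeneous metric in which the splitting is orthogonal, the integrand is the absolute value of the integral of $\psi_j^*\lambda_0$ along the orbit segment of length $t$.
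For this metric, the integral over $M$ equals
\[
t\,\Big|\int_M\psi_j^*\lambda_0\wedge(\omega^j)^2\Big|=t\,|P(s_j)| .
\]
Hence $\inf_tE_j(t)/t=\lim_{t\to\infty}E_j(t)/t=|P(s_j)|$.
Letting $j\to\infty$ with $t$ fixed, we obtain
\[
E(t)\geq t\,|P(s)|\qquad\text{for all }t>0 .
\]

Since $P(s)\neq0$, the subadditive ergodic theorem shows that the top Lyapunov exponent $\chi$ of $\varphi^t$ on $\nu$ is positive on a set of positive measure.
The linearized flow preserves $J$ and $\omega$, so on this set the exponents are $\chi,\chi,-\chi,-\chi$, and the two Oseledets subspaces are complex lines.
One consists of the vectors that decay exponentially in forward time, and the other of those that do so in backward time.
The bounded invariant endomorphism $I_\infty$ preserves both lines.
Being nilpotent, it vanishes on a set of positive measure, which is a contradiction.
So $(I_j)$ is bounded, and a subsequence converges smoothly.

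\subsubsection{End of the proof}

In both cases we have $I_j\to I$ with $I^2=1$.
Let the $\nu_{j,\alpha}$ be the common eigenspaces of $A_j$ and $I_j$, labelled as on the model, and set
\[
g_j=\omega^j(I_j\cdot,\cdot).
\]
The contracting and expanding bundles are isotropic for the invariant form $\omega^j$, so $g_j$ is symmetric.
It converges to the nondegenerate form $\omega(I\cdot,\cdot)$.
This gives the required split structures.
\qed

\section{Proof of the main theorem}
\label{section:proof}

Combining Propositions \ref{prop:recover} and \ref{prop:rigidity} gives the following statement.

\begin{proposition}
\label{prop:open_closed}
Let $(\omega^j,\lambda^j)\to(\omega,\lambda)$ be stable pairs on $M$.
\begin{enumerate}[label=(\roman*),font=\normalfont]
\item If $\omega$ is standard and lies in the class $[\omega_0]$, then $\omega^j$ is standard for large $j$.
\item If every $\omega^j$ is standard and lies in the class $[\omega_0]$, then $\omega$ is standard.
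\end{enumerate}
\end{proposition}
\begin{proof}
For (i), Corollary \ref{cor:basic}(ii) lets us apply one isotopy to the whole sequence so that $\omega=\omega_s$.
By case (a) of Propositions \ref{prop:recover} and \ref{prop:rigidity}, every subsequence contains standard terms, which proves the claim.
For (ii), Corollary \ref{cor:basic}(ii) puts us in case (b).
The same two propositions show that the foliation of $\omega$ is isotopic to that of some $\omega^j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Consider a stable homotopy, parametrized by $[0,1]$, that starts at $\omega_1$.
By Proposition \ref{prop:open_closed}, the set of parameters at which it is standard is open and closed.
It contains $0$, so it is the whole interval.
The theorem now follows from Corollary \ref{cor:basic}(ii).
\end{proof}

\section{Applications}
\label{section:applications}

We now prove the results stated in Section \ref{subsection:applications}.

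\subsection{Stable Hamiltonian structures with a first integral}

The construction below extends the three-dimensional one of \cite{CV}.
We represent a Chern class by a submanifold of codimension two, and arrange for its Thom form to be basic for a Reeb flow.

\begin{proposition}
\label{prop:existence}
Let $W$ be a closed almost contact manifold of dimension $2k+1$ and let $L\to W$ be a complex line bundle.
There are a contact form $\beta$ in the given homotopy class and a closed $2$-form $\tau$ representing $c_1(L)$ such that $\tau$ is basic for the Reeb foliation of $\beta$.
If $L$ is nontrivial, we may also arrange that this foliation has a nonconstant basic function.
\end{proposition}
\begin{proof}
We argue by induction on $k$.
The case $k=0$ is clear.
For $k\geq1$, let $W'\subset W$ be the zero set of a transverse section of $L$.
Its normal bundle is $L|_{W'}$.

Consider the complex bundle $E=(\R\oplus TW)|_{W'}$, of rank $k+1$.
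Since $\dim W'=2k-1$, there is a complex linear monomorphism $L|_{W'}\to E$.
Any two real monomorphisms $L|_{W'}\to E$ are homotopic, because the Stiefel manifold of $2$-frames in $\R^{2k+2}$ is $(2k-1)$-connected.
After a homotopy of the almost contact structure, we may therefore assume that
\[
E=(\R\oplus TW')\oplus L|_{W'}
\]
is a sum of complex bundles.
In particular, $W'$ is almost contact.

By induction, there are a contact form $\beta'$ on $W'$ in this homotopy class and a basic representative of $c_1(L|_{W'})$.
Choose a unitary connection on $L|_{W'}$ having this representative as its Chern form.
Let $\theta$ be its angular form on the complement of the zero section, and let $\varrho$ be the squared norm.
The form
\[
\beta=\beta'+\varrho\,\theta
\]
is smooth, and it is a contact form near the zero section.
Its Reeb field is the horizontal lift $V$ of the Reeb field of $\beta'$, because $V$ annihilates $\theta$, $d\varrho$, $d\theta$ and $d\beta'$.
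On a small tubular neighborhood of $W'$, this contact form lies in the given almost contact homotopy class.
By Theorem \ref{thm:BEM}, it extends from $\{\varrho\leq\varepsilon\}$ to a contact form on $W$ in the given class, for some $\varepsilon>0$.

Let $f$ be a function equal to $-1$ near $0$ and supported in $[0,\varepsilon)$.
Then
\[
\tau=\frac1{2\pi}\,d\big(f(\varrho)\,\theta\big)
\]
extends smoothly to $W$.
It is a Thom form of $W'$, so it represents $c_1(L)$, and $\iota_V\tau=0$.
If $L$ is nontrivial, then $W'$ is nonempty and $f(\varrho)$ is a nonconstant basic function.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:failure}]
By Lemma \ref{lemma:forms}(ii), we have $[\omega_1]=b\,c_1(L)$ for some $b\in\R$ and a nontrivial line bundle $L$.
Apply Proposition \ref{prop:existence} to $L$ and the almost contact structure of $\omega_1$, and set
\[
\omega'=\kappa\,d\beta+b\,\tau .
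\]
For large $\kappa$, the forms $\kappa\,d\beta+tb\,\tau$ with $t\in[0,1]$ are nondegenerate on $\ker\beta$, and their kernel is spanned by the Reeb field.
Hence $(\omega',\beta)$ is a stable pair, $[\omega']=[\omega_1]$, and $\omega'$ is homotopic to $\omega_1$ through $2$-forms of maximal rank.
By Theorem \ref{thm:McDuff}, the two are homotopic through cohomologous Hamiltonian structures.

The characteristic foliation of $\omega'$ has a nonconstant basic function.
By Corollary \ref{cor:basic}(i), $\omega'$ is not standard.
By Theorem \ref{thm:main}, it is not stably homotopic to $\omega_1$.
\end{proof}

\subsection{Varying the cohomology class}

\begin{proof}[Proof of Theorem \ref{thm:varying}]
We are in the real case with $m\geq3$ and $m\neq4$, so $\fz(\fh)=\ft$.
Because of the roots $\pm(0,i)$, the form $\omega^\xi$ is degenerate for $\xi\in\R X$.
By Corollary \ref{cor:basic}(i), every standard Hamiltonian structure is therefore isotopic to $r\omega_s$ for some $r\neq0$.
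It suffices to show that being standard is an open and closed condition among all stable pairs.
Openness follows from Proposition \ref{prop:open_closed}(i) after dividing by $r$.

For closedness, let $(\omega^j,\lambda^j)\to(\omega,\lambda)$ be stable pairs with
\[
\omega^j=r_j\psi_j^*\omega_{s_j},\qquad d\lambda^j=a_j\psi_j^*d\lambda_0 .
\]
The cohomology classes converge, so $r_j\to r$.
If $r\neq0$, we apply Proposition \ref{prop:open_closed}(ii) to $\omega^j/r_j$.
It remains to exclude $r=0$.

Suppose that $r=0$.
We can write $\omega^j=r_j\omega_0+d\beta_j$ with $(\beta_j)$ convergent.
By \eqref{eq:helicity}, the numbers
\[
\Hel_{r_j\omega_0}(\omega^j)=r_j^{n+1}\int_0^{s_j}P(t)\,dt
\]
are bounded.
By \eqref{eq:P}, so are the numbers $q_j=r_j^{n+1}s_jP(s_j)$.
By \eqref{eq:volume}, the numbers $v_j=a_jr_j^nP(s_j)$ converge to a positive limit.
The nonzero eigenvalues of $A_j$ are
\[
\frac{a_j}{r_js_j}=\frac{v_j}{q_j}\qquad\text{and}\qquad\frac{v_j}{q_j}\cdot\frac{s_j}{s_j\pm i}.
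\]
They are bounded, so $|q_j|$ is bounded away from zero, which forces $|s_j|\to\infty$.
Consequently all the nonzero eigenvalues stay away from zero.

It follows that the bundles $\ker A_j$, of rank $2(m-2)$, converge smoothly to a spectral subbundle of $A$.
The form $\omega$ is nondegenerate on this subbundle, since spectral subspaces of $A$ with disjoint spectra are $\omega$-orthogonal.
Thus the integrable distributions
\[
\mathcal K_j=\ker\lambda^j\cap\ker d\lambda^j
\]
converge smoothly, and $\omega^j$ is uniformly nondegenerate on them.
Every leaf of $\mathcal K_j$ contains a disc of a fixed size, so its symplectic volume is bounded below independently of $j$.

We now find a leaf that violates this bound.
Let $F=SO(m)/C$ be a fiber of the projection from $M$ to the unit tangent bundle of $N$.
It is closed and simply connected, and its tangent bundle projects isomorphically onto $\nu^0$.
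Moving $\psi_j^{-1}(F)$ by the flow of the vector field $V_j\in\ker\omega^j$ with $\lambda^j(V_j)=1$ gives an immersion $F\times\R\to M$ tangent to $\ker d\lambda^j$.
The pullback of $\lambda^j$ is $dt+dh$ for some function $h$ on $F$.
The graph $t=-h$ is a closed immersed integral manifold of $\mathcal K_j$, so it covers a leaf.
It is homotopic to $F$, so its symplectic volume is
\[
\Big|\,r_j^{m-2}\int_F\omega_0^{m-2}\Big|,
\]
which tends to zero.
This contradiction shows that $r\neq0$.
\end{proof}

\end{document}
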